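# Rigid structures with large automorphism group on all closed 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed 3-manifold, and every closed stably parallelizable manifold, carries an analytic rigid geometric structure of algebraic type whose automorphism group is noncompact and has finitely many orbits. Without an invariant volume, this refutes the topological form of the vague general conjecture of D'Ambra and Gromov.

## 1. Introduction

By the theorem of Ferrand and Obata, a closed Riemannian manifold with noncompact conformal group is a sphere. Thus the size of an automorphism group can determine the underlying manifold. Lorentz geometry offers further instances. D'Ambra [DA] proved that a closed, simply connected, analytic Lorentz manifold has compact isometry group, and in dimension three one knows the following.

**Theorem 1.1** ([Ze]). *A closed Lorentz 3-manifold whose isometry group has noncompact identity component is finitely covered by a torus bundle over the circle, or by a quotient of $\widetilde{\mathrm{PSL}}(2,\mathbb R)$ by a lattice.*

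Gromov's rigid geometric structures of algebraic type [Gr] give a common framework for such statements (see Section 3.1 for the definition). The *vague general conjecture* of D'Ambra and Gromov [DG] predicts that closed manifolds with such a structure, and with a sufficiently large automorphism group, are almost classifiable. No invariant volume is assumed. The word "large" usually means noncompact, or having a dense orbit. The survey [Me] discusses the conjecture and the results which support it.

Some flexibility is already visible in the known examples. Algebraic actions preserve rigid structures [Gr], and one may also take finite covers, or products with Riemannian manifolds. These constructions produce special manifolds, however. For instance, a theorem of Viterbo (see [Kh]) excludes hyperbolic manifolds of dimension at least three from the real loci of smooth uniruled projective varieties. The most basic topological test of the conjecture is therefore the following.

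**Question.** *Does a rigid structure of algebraic type with noncompact automorphism group restrict the topology of a closed 3-manifold? In any dimension, does it prevent the manifold from being hyperbolic?*

We show that both answers are negative.

### 1.1. Statement of results

In the statements, manifolds are smooth and connected, of dimension $n\geq 2$. We call a geometric structure *quasihomogeneous* if its local automorphisms are transitive on a dense open set.

#### 1.1.1. Absence of topological restrictions

**Theorem A.** *Let $M$ be a closed $n$-manifold. Assume that $n=3$, or that $M$ is stably parallelizable. Then $M$ carries a real analytic, quasihomogeneous, rigid geometric structure $\phi$ of algebraic type such that:*

1. *The group $\operatorname{Aut}(M,\phi)$ contains $\mathbb R^n$ as a closed subgroup of finite index. In particular it is noncompact.*
2. *This group has finitely many orbits on $M$.*

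The structure $\phi$ has order two, like a connection, and takes its values in a linear representation. It is thus of affine algebraic type.

**Corollary 1.2.** *Structures as in Theorem A exist:*

1. *on some finite cover of every closed hyperbolic manifold;*
2. *on every homotopy sphere;*
3. *for each $n\geq4$ and each finitely presented group $\Lambda$, on a closed $n$-manifold with fundamental group $\Lambda$.*

By the last point, any classification of these manifolds would contain the isomorphism problem for finitely presented groups, which is unsolvable.

#### 1.1.2. Dense orbits

In Theorem A there are in general several open orbits. Requiring a single dense orbit still does not exclude hyperbolic manifolds.

**Theorem B.** *For $n=3$ and $n=4$, there is a closed $n$-manifold, homeomorphic to a hyperbolic manifold, with an analytic rigid structure of algebraic type whose automorphism group is noncompact and has a dense open orbit.*

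#### 1.1.3. Degenerate framings versus rigid structures

Both theorems rest on a result about the *nondegenerate* actions of $\mathbb R^n$ on $n$-manifolds studied by Zung and Minh [ZM] (see Definition 2.1).

The generators of such an action form a framing which degenerates along a divisor. Degenerate framings are the model for the almost rigid structures of Benveniste and Fisher [BF]; see also [BZ]. The framing is not rigid at a fixed point, because a diffeomorphism tangent to the identity to order $k$ preserves the $k$-jet of every vector field vanishing at that point. Moreover, [BF] gives actions which preserve an almost rigid structure but no rigid structure of algebraic type. This never happens for nondegenerate actions.

**Theorem C.** *Let $\rho$ be a nondegenerate action of $\mathbb R^n$ on a closed $n$-manifold $M$. Then $M$ has a real analytic structure, and an analytic rigid geometric structure $\phi$ of order two and affine algebraic type, whose local automorphisms are exactly the local diffeomorphisms preserving each generator of $\rho$. The group $\rho(\mathbb R^n)$ has finite index in $\operatorname{Aut}(M,\phi)$.*

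No integrality or convexity is required of the weights of $\rho$. The theorem applies, for example, to all the topological toric manifolds of [IFM].

Our results have two limits. The groups in Theorems A and B preserve no volume form, so we say nothing about the conjecture for unimodular structures. We also do not know whether every closed manifold of dimension at least four has a rigid structure of algebraic type with noncompact automorphism group.

### 1.2. Outline of the proofs and plan of the paper

Section 2 presents nondegenerate actions and two families of examples.

Theorem C is proved in Section 3. Each linearizing chart carries an invariant flat connection, which extends to $M$ with poles. We cannot glue these connections by an invariant partition of unity, since invariant continuous functions are constant. Instead we construct invariant sections of natural vector bundles which vanish along the poles, but nowhere in the given chart. Multiplying by them removes the poles and loses no information in the chart.

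Section 4 supplies the actions needed for Theorem A. We pull back a periodic action of very small period by a fold map, and then repair it along the folds.

The results are assembled in Section 5.

## 2. Nondegenerate actions and first examples

### 2.1. Diagonal charts

Let $\rho$ be a smooth action of $\mathbb R^n$ on an $n$-manifold $M$. We write $X_a$ for the generator associated with $a\in\mathbb R^n$, and extend this notation to $a\in\mathbb C^n$ by complex linearity.

Consider a chart with values in $\mathbb R^h\times\mathbb C^e$, where $h+2e=n$. Let $w_1,\dots,w_n$ be the list of its real coordinates, its complex coordinates and their conjugates. The chart is *diagonal* if
$$X_a=\sum_{i=1}^n\lambda_i(a)\,w_i\frac{\partial}{\partial w_i}\qquad\text{for all }a,$$
where $(\lambda_i)$ is a basis of $(\mathbb C^n)^*$. We call the dual basis $(b_i)$ the *basis of the chart*. It is stable under conjugation, and $X_{b_i}=w_i\,\partial/\partial w_i$. The chart is *real* if $e=0$. Its image need not contain the origin.

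**Definition 2.1.** The action is *nondegenerate* if $M$ is covered by diagonal charts. It is *totally hyperbolic* if these charts can be chosen real and there is a fixed point.

Nondegeneracy is defined in [ZM] by a condition on linear parts. Their local normal form shows that the two definitions agree: it suffices to replace each translated coordinate $y$ by $e^y$. We will only use Definition 2.1.

Let $\Omega$ be the set where the generators span the tangent space. In a diagonal chart it is given by $w_1\cdots w_n\neq0$, so it is open and dense.

**Lemma 2.2.** *Let $\rho$ be a nondegenerate action on a closed connected manifold.*

1. *The diagonal charts form a real analytic atlas.*
2. *There are finitely many orbits, and the open ones are the components of $\Omega$.*
3. *The group $\rho(\mathbb R^n)$ has finite index in the group of diffeomorphisms preserving every $X_a$.*

**Proof.** Let $f$ be a smooth function on a diagonal chart such that $X_af=\mu(a)f$, with $\mu$ linear. Then $w_i\,\partial f/\partial w_i=\mu(b_i)f$ for all $i$. We work on a small product of intervals and discs centered at a given point, and examine one variable at a time.

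If the variable does not vanish at the center, the equations make $f$ proportional to a branch of $x^m$, or of $z^m\bar z^{m'}$. If it vanishes at the center, then $f$ is smooth and positively homogeneous in this variable. It is therefore polynomial in it, and again proportional to a monomial. Hence $f$ is a constant times a product of such factors, and is analytic. This applies to the coordinates of any other diagonal chart, which proves the first point.

A connected part of a chart on which the set $\{i: w_i=0\}$ is constant lies in one orbit. So each point has a neighborhood meeting at most $3^n$ orbits. The second point follows by compactness.

A diffeomorphism $f$ preserving the generators sends diagonal charts to diagonal charts, so it is analytic. It permutes the finitely many open orbits. If it preserves the open orbit of $x$, write $f(x)=\rho(a)x$. Then $f=\rho(a)$ on this orbit, hence everywhere. ♦

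### 2.2. The grid action

Fix $\varepsilon>0$. On $\mathbb R^n$, with coordinates $y_1,\dots,y_n$, put
$$X_a=\sum_{i=1}^n a_i\,\frac{\varepsilon}{\pi}\sin\Big(\frac{\pi y_i}{\varepsilon}\Big)\frac{\partial}{\partial y_i}.\tag{1}$$
The functions $\tan(\pi y_i/2\varepsilon)$ and $\cot(\pi y_i/2\varepsilon)$ are eigenfunctions of $X_a$, with eigenvalues $a_i$ and $-a_i$. They provide real diagonal charts around every point.

We write $Z=X_{(1,\dots,1)}$. The sinks of $Z$ are the points all of whose coordinates are odd multiples of $\varepsilon$. The fields (1) are invariant under $y\mapsto-y$, so they are also defined on $(\mathbb R^n\setminus\{0\})/\{\pm1\}$.

### 2.3. Actions associated with polytopes

The next examples are classical in toric topology (see [DJ], [IFM], [ZM]). We describe them through the potential of Guillemin [Gu].

Let $\Pi=\{\ell_1\geq0,\dots,\ell_m\geq0\}\subset\mathbb R^n$ be a compact simple polytope with $m$ facets. Let $u_i\in(\mathbb R^n)^*$ be the linear part of $\ell_i$, and set
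$$M_\Pi=\{(y,x)\in\mathbb R^n\times\mathbb R^m:\ x_i^2=\ell_i(y)\text{ for all }i\}.$$
Since $\Pi$ is simple, $M_\Pi$ is a closed connected $n$-manifold. It consists of $2^m$ copies of $\Pi$ glued along their facets. The sign changes of the $x_i$ permute these copies transitively.

**Proposition 2.3.** *There is a totally hyperbolic action on $M_\Pi$ which commutes with the sign changes, and whose open orbits are the interiors of the copies of $\Pi$.*

**Proof.** Where no $x_i$ vanishes, define $\Phi=\sum_i(\log|x_i|)\,u_i\in(\mathbb R^n)^*$.

Take any point of $M_\Pi$, and number the facets so that exactly $x_1,\dots,x_h$ vanish there. Choose a basis $(v_k)$ of $\mathbb R^n$ with $u_i(v_k)=\delta_{ik}$ for $i\leq h$. Put
$$w_k=x_k\prod_{j>h}|x_j|^{u_j(v_k)}\quad(k\leq h),\qquad w_k=\prod_{j>h}|x_j|^{u_j(v_k)}\quad(k>h).$$

Locally, $\{x_1=\dots=x_h=0\}$ is a face of $\Pi$, whose direction is spanned by the $v_k$ with $k>h$. On this face, for $k,l>h$, the derivative of $\log w_k$ along $v_l$ is
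$$\frac12\sum_{j>h}\frac{u_j(v_k)\,u_j(v_l)}{\ell_j}.$$
This matrix is positive definite, because the $u_i$ span $(\mathbb R^n)^*$. For $k\leq h$, the function $w_k$ is $x_k$ times a positive function. Hence $w$ is a chart at our point.

We have $\log|w_k|=\Phi(v_k)$. So $\Phi$ is a local diffeomorphism, and it pulls back the constant field $c\in(\mathbb R^n)^*$ to $\sum_k c(v_k)\,w_k\,\partial/\partial w_k$. These fields extend smoothly to $M_\Pi$ and commute. They vanish at the vertices, and they are invariant under the sign changes because $\Phi$ is. ♦

## 3. From a degenerate framing to a rigid structure

### 3.1. Rigid geometric structures

Let $D^r$ be the algebraic group of $r$-jets at $0$ of local diffeomorphisms of $\mathbb R^n$ fixing $0$. Let $F^rM$ be the principal $D^r$-bundle of $r$-frames of $M$.

A *geometric structure of order $r$ and algebraic type* is a smooth equivariant map $\phi$ from $F^rM$ to a smooth real algebraic variety with an algebraic action of $D^r$. The type is *affine* if this variety is affine.

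For $k\geq r$, let $\mathrm{Is}^k(x)$ be the group of $k$-jets of local diffeomorphisms which fix $x$ and preserve the $(k-r)$-jet of $\phi$ along the fiber over $x$. The structure is *rigid* if, for some $k$, the projection $\mathrm{Is}^{k+1}(x)\to\mathrm{Is}^k(x)$ is injective at every $x$.

We will use two algebraic representations of $D^2$. Complex vector spaces are regarded as real ones when they are targets of structures.

- Let $E$ be the space of 1-jets at $0$ of complex vector fields on $\mathbb R^n$. We write its elements as pairs $(V,A)$, consisting of the value and the Jacobian matrix. A complex vector field $X$ on $M$ defines an equivariant map $j(X):F^2M\to E$.
- The affine transformation law of Christoffel symbols extends to a linear action of $D^2$ on $\mathbb R\oplus\big(S^2(\mathbb R^n)^*\otimes\mathbb R^n\big)$. A torsion-free connection $\nabla$ defines an equivariant map $\gamma(\nabla)=(1,\Gamma)$ to this space.

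**Lemma 3.1.** *Let $\phi$ be a structure of order two with values in a direct sum of representations. Suppose that, over a neighborhood of $x$, one component of $\phi$ equals $T\otimes\gamma(\nabla)$. Here $\nabla$ is a smooth torsion-free connection, and $T$ is a smooth equivariant map to a representation which does not vanish over $x$. Then for every $k\geq2$, an element of $\mathrm{Is}^k(x)$ is determined by its 1-jet.*

**Proof.** The map $T\otimes\gamma(\nabla)$ consists of $T$ and $T\otimes\Gamma$. At a frame over $x$, choose a scalar component $\tau$ of $T$ which is not zero. An element $f$ of $\mathrm{Is}^k(x)$ preserves the $(k-2)$-jets of $\tau$ and $\tau\Gamma$, hence that of $\Gamma$. In coordinates, this says that
$$\partial_i\partial_jf^l=\sum_m\Gamma^m_{ij}\,\partial_mf^l-\sum_{p,q}(\Gamma^l_{pq}\circ f)\,\partial_if^p\,\partial_jf^q$$
holds to order $k-2$ at $x$. The derivatives of $f$ of orders $2,\dots,k$ are then determined inductively by the first ones. ♦

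### 3.2. Invariant connections with poles

For the rest of Section 3, $\rho$ is a nondegenerate action on a closed manifold $M$, which we endow with the analytic structure of Lemma 2.2.

Fix a finite atlas of diagonal charts $U_\alpha$. Let $B_\alpha\subset\mathbb C^n$ be the basis of $U_\alpha$, and let $B$ be the finite set $\bigcup_\alpha B_\alpha$.

Fix $\alpha$. Write $B_\alpha=\{b_1,\dots,b_n\}$, with dual basis $(\lambda_i)$, and define a commutative product on $\mathbb C^n$ by
$$a*c=\sum_i\lambda_i(a)\lambda_i(c)\,b_i.$$
It preserves $\mathbb R^n$, since $B_\alpha$ is stable under conjugation. The generators commute and form a framing of $\Omega$. So the formula
$$\nabla^\alpha_{X_a}X_c=X_{a*c}$$
defines a torsion-free connection on all of $\Omega$.

**Lemma 3.2.** *On $U_\alpha\cap\Omega$, the connection $\nabla^\alpha$ is the flat connection of the chart $U_\alpha$. In any chart of the atlas, with coordinates $(w'_i)$ and basis $(b'_i)$, its Christoffel symbols become analytic after multiplication by*
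$$\prod_{i\,:\,b'_i\notin B_\alpha}(w'_i)^2 .$$

**Proof.** Let $(\lambda'_k)$ be dual to $(b'_k)$. Substituting $X_{b'_i}=w'_i\,\partial/\partial w'_i$ in the definition gives
$$\Gamma^k_{ij}=\Big(\lambda'_k(b'_i*b'_j)-\delta_{ij}\delta_{jk}\Big)\frac{w'_k}{w'_i\,w'_j}.\tag{2}$$
If the chart is $U_\alpha$, all these symbols vanish.

In general, each symbol is a constant times a Laurent monomial whose exponents are at least $-2$. It remains to check that $w'_i$ has no negative exponent in a nonzero symbol when $b'_i\in B_\alpha$. By symmetry in the lower indices, we need only consider the $\Gamma^k_{ij}$.

Write $b'_i=b_l$. Then $b'_i*b'_j=\lambda_l(b'_j)\,b'_i$, and $\lambda_l(b'_i)=1$. So (2) gives
$$\Gamma^k_{ij}=0\ \ (k\neq i),\qquad \Gamma^i_{ii}=0,\qquad \Gamma^i_{ij}=\lambda_l(b'_j)/w'_j\ \ (j\neq i).$$
None of these involves $w'_i$. ♦

### 3.3. Invariant cut-offs

Consider the subset of $E$ given by
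$$\mathcal C=\{(V,A):\ V=0,\ A^2=A,\ \operatorname{tr}A=1\}.$$
It consists of the jets which vanish at the origin and whose linear part is a projector of rank one. It is therefore $D^2$-invariant.

Let $Q$ be the space of complex polynomials of degree at most two on $E$ which vanish on $\mathcal C$. This is a finite dimensional algebraic representation of $D^2$, and the common zero set of its elements is exactly $\mathcal C$. For $b\in B$, we define an analytic equivariant map
$$\tau_b:F^2M\to Q^*,\qquad \tau_b(\xi)(q)=q\big(j(X_b)(\xi)\big).$$

**Lemma 3.3.** *Let $U$ be a chart of the atlas, with coordinates $(w_i)$ and basis $(b_i)$, and let $b\in B$.*

1. *If $b=b_i$, then over $U$ the map $\tau_b$ is the product of $w_i$ and an analytic map.*
2. *If $b$ is none of the $b_i$, then $\tau_b$ vanishes nowhere over $U$.*

**Proof.** In the first case, $X_b=w_iY$ with $Y=\partial/\partial w_i$. In any frame, the Leibniz rule gives
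$$j(X_b)=(0,\,Y\otimes dw_i)+w_i\,j(Y).$$
Since $dw_i(Y)=1$, the first term is an analytic map with values in $\mathcal C$. Expanding $q\in Q$ around this term shows that $q(j(X_b))$ is divisible by $w_i$.

For the second point, suppose that $\tau_b$ vanishes at a frame over $x\in U$. Then $X_b$ vanishes at $x$, and its linear part there is a projector of rank one. In the chart, this linear part is $\operatorname{diag}(\lambda_1(b),\dots,\lambda_n(b))$, where $(\lambda_i)$ is dual to $(b_i)$. So one $\lambda_i(b)$ equals $1$ and the others vanish. This means that $b=b_i$. ♦

### 3.4. Proof of Theorem C

For each $\alpha$, set
$$T_\alpha=\bigotimes_{b\in B\setminus B_\alpha}\tau_b^{\otimes2},\qquad\qquad \phi_\alpha=T_\alpha\otimes\gamma(\nabla^\alpha),$$
an empty tensor product being $1$. The equivariant map $\phi_\alpha$ is at first defined over $\Omega$. We check that it extends.

In a chart $(w'_i)$ of the atlas, the components of $\gamma(\nabla^\alpha)$ are linear combinations of $1$ and the symbols (2), with coefficients analytic on the frame bundle. By the first point of Lemma 3.3, $T_\alpha$ is divisible by the product appearing in Lemma 3.2. Hence $\phi_\alpha$ extends analytically over this chart. Since $\Omega$ is dense, we obtain an analytic equivariant map on all of $F^2M$.

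Let $e_1,\dots,e_n$ be the standard basis of $\mathbb R^n$, and define
$$\phi=\big(X_{e_1},\dots,X_{e_n},\,(\phi_\alpha)_\alpha\big).$$
This is an analytic structure of order two, with values in a finite dimensional algebraic representation of $D^2$.

Every point lies in some $U_\alpha$. Over $U_\alpha$, the connection $\nabla^\alpha$ extends smoothly by Lemma 3.2, and $T_\alpha$ vanishes nowhere by the second point of Lemma 3.3. Lemma 3.1 then shows that $\phi$ is rigid.

A local automorphism of $\phi$ preserves the generators, since they are components of $\phi$. Conversely, a local diffeomorphism preserving the generators preserves $\Omega$, each $\nabla^\alpha$ and each $\tau_b$. It therefore preserves $\phi$ over $\Omega$, and everywhere by density. The statement on the index is the third point of Lemma 2.2. ♦

## 4. From fold maps to actions

Totally hyperbolic actions were constructed on surfaces in [ZM], where the existence problem in higher dimension is raised, and on $S^3$ and $\mathbb{RP}^3$ in [Bo]. We now construct the ones that Theorem A requires.

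Throughout this section, $P$ denotes either $\mathbb R^n$ or $(\mathbb R^n\setminus\{0\})/\{\pm1\}$.

### 4.1. Existence of fold maps

A smooth map between $n$-manifolds is a *fold map* if, near each critical point, it reads $(x,v)\mapsto(x,v^2)$ in suitable charts, with $x\in\mathbb R^{n-1}$. We use the following form, due to Ando, of Eliashberg's folding theorem [El].

**Theorem 4.1** ([An]; see also [SSS, Theorem 2.1]). *Let $g:M\to M'$ be a continuous map between connected manifolds of the same dimension $n\geq2$, with $M$ closed. If there is a fiberwise surjective bundle map $TM\oplus\underline{\mathbb R}\to g^*TM'$, then $g$ is homotopic to a fold map.*

**Corollary 4.2.** *A manifold $M$ as in Theorem A has a fold map to one of the two spaces $P$.*

**Proof.** If $M$ is stably parallelizable, then $TM\oplus\underline{\mathbb R}$ is trivial, and we take $P=\mathbb R^n$.

Now let $n=3$. Put $L=\det TM$ and $W=L\oplus L\oplus L$. The bundles $W$ and $TM$ have the same orientation character. So the twisted Euler class of $W$ lies in a group isomorphic to $\mathbb Z$, by Poincaré duality. This class is killed by $2$ because the rank is odd, hence it is zero. Thus $W$ has a nowhere vanishing section.

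Such a section defines a map $g:M\to P=(\mathbb R^3\setminus\{0\})/\{\pm1\}$ with $g^*TP\cong W$.

The second Stiefel–Whitney class of $W$ is $w_1(M)^2$, which equals $w_2(M)$ by Wu's formula. Bundles of rank four over a 3-complex are classified by their first two Stiefel–Whitney classes, since $\pi_2(\mathrm O(4))=0$. Therefore $TM\oplus\underline{\mathbb R}\cong W\oplus\underline{\mathbb R}$, and Theorem 4.1 applies. ♦

### 4.2. Making a hypersurface transverse to the grid

A local diffeomorphism to $P$ provides local coordinates $y_1,\dots,y_n$, defined up to a common sign. We write $\partial_i=\partial/\partial y_i$, and keep the notation $X_a$ and $Z$ for the pullbacks of the fields (1).

**Lemma 4.3.** *Let $N$ be a closed $(n-1)$-manifold, not necessarily connected. Let $\iota:N\times(0,\delta)\to P$ be a local diffeomorphism, and let $t$ be the second coordinate. For $\varepsilon$ small enough, there is a diffeomorphism $\Theta$ of $N\times(0,\delta)$, supported in $C=N\times[\delta/4,3\delta/4]$, such that*
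$$\Theta_*Z=-2t\,\frac{\partial}{\partial t}\quad\text{near }N\times\{\delta/2\}.$$

**Proof.** Choose $\eta>0$ such that $\max_i|\partial_it|>\eta$ on $C$. Let $\theta$ be a smooth odd function which is zero on $[-\eta,\eta]$ and positive on $(\eta,\infty)$. The vector field
$$Y=\sum_i\theta(\partial_it)\,\partial_i$$
is well defined, and $Yt>0$ on $C$. Since $Z=O(\varepsilon)$, the following two properties hold for small $\varepsilon$.

- We have $(Y-Z)t>0$ on $C$.
- Each $x\in C$ has a neighborhood $Q_x$ which the coordinates $y$ identify with the cube of half-side $5\varepsilon$ centered at $y(x)$. On $Q_x$, each $\partial_it$ varies by less than $\eta$, and $t$ varies by less than $\delta/8$.

*Step 1: a piecewise linear function.* Let $\Sigma$ be the set of sinks of $Z$ at which $t\geq\delta/2$. For $x\in C$, put
$$G(x)=\min\Big(2\varepsilon,\ \min_{s\in\Sigma\cap Q_x}\ \max_i|y_i(x)-y_i(s)|\Big).$$
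This function is Lipschitz. It equals $2\varepsilon$ near $\{t=\delta/4\}$, where $\Sigma\cap Q_x$ is empty. It is at most $\varepsilon$ near $\{t=3\delta/4\}$, where $\Sigma$ contains all the sinks of $Q_x$.

We claim that, almost everywhere on $O=\{9\varepsilon/8<G<15\varepsilon/8\}$,
$$ZG\geq\frac\varepsilon\pi\sin\frac\pi8\qquad\text{and}\qquad YG\leq0.\tag{3}$$

At almost every $x\in O$, the numbers $|y_i(x)-m\varepsilon|$, with $1\leq i\leq n$ and $m$ odd, are pairwise distinct. Fix such a point $x$, and let $s\in\Sigma$ realize the minimum. Near $x$ we have $G=\sigma\,(y_i-y_i(s))$, for one index $i$ and one sign $\sigma$. Moreover $|y_j(x)-y_j(s)|<G(x)$ for $j\neq i$.

Since $y_i(s)$ is an odd multiple of $\varepsilon$, formula (1) gives
$$ZG=-\frac\varepsilon\pi\sin\frac{\pi G}{\varepsilon}.$$
This yields the first inequality of (3).

Next, $YG(x)=\theta(\sigma\,\partial_it(x))$. Suppose that this number is positive. Then $\sigma\,\partial_it(x)>\eta$, so $\sigma\,\partial_it>0$ on $Q_x$. Let $s'\in Q_x$ be the sink obtained from $s$ by adding $2\sigma\varepsilon$ to its $i$-th coordinate. Then $t(s')>t(s)$, so $s'\in\Sigma$. But
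$$|y_i(x)-y_i(s')|=2\varepsilon-G(x)<G(x),$$
and the other coordinates of $s'$ are those of $s$. Thus $s'$ is strictly closer to $x$ than $s$ is, a contradiction. This proves (3).

*Step 2: smoothing.* By (3), the derivatives $ZG$ and $(Z-Y)G$ are bounded below by a positive constant almost everywhere on $O$. Convolution in charts and a partition of unity give a smooth function $G'$ on $C$ such that $|G'-G|<\varepsilon/8$, and such that
$$ZG'>0\quad\text{and}\quad(Y-Z)G'<0\qquad\text{on the compact set }\{5\varepsilon/4\leq G\leq7\varepsilon/4\}.$$
The level set $S=\{G'=3\varepsilon/2\}$ lies in this compact set. It is therefore a closed hypersurface in the interior of $C$, transverse to both $Z$ and $Y-Z$.

*Step 3: straightening.* Each trajectory of $Y-Z$ in $C$ runs from $\{t=\delta/4\}$, where $G'>3\varepsilon/2$, to $\{t=3\delta/4\}$, where $G'<3\varepsilon/2$. Along it, $G'$ has negative derivative at every point of $S$. So the trajectory meets $S$ exactly once. It also meets $N\times\{\delta/2\}$ exactly once, transversely.

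Sliding along these trajectories gives a diffeomorphism, supported in the interior of $C$, which carries $S$ to $N\times\{\delta/2\}$. The image of $Z$ is transverse to this level, and points toward smaller values of $t$ because $ZG'>0$ on $S$. The field $-2t\,\partial/\partial t$ has the same two properties.

The flows of these two fields define two bicollars of the level, with the same coorientation. By uniqueness of tubular neighborhoods, a further diffeomorphism supported near the level identifies their germs. The composite is the required $\Theta$. ♦

### 4.3. Extending the action across the folds

**Proposition 4.4.** *A closed $n$-manifold $M$ with a fold map $\psi:M\to P$ has a totally hyperbolic action of $\mathbb R^n$.*

**Proof.** The critical set $N$ of $\psi$ is a closed hypersurface. It is nonempty, because $P$ is connected and noncompact.

The restriction $\psi|_N$ is an immersion. Let $\nu$ be its unit normal, chosen to point to the side on which $\psi$ takes its nearby values. For $\delta$ small, $\iota(x,t)=\psi(x)+t\,\nu(x)$ is a local diffeomorphism from $N\times(-\delta,\delta)$ to $P$.

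Near $N$ we can write $\psi=\iota\circ q$, where $q=(q_1,q_2)$ satisfies $q(x)=(x,0)$ on $N$. The function $q_2$ is nonnegative and vanishes exactly on $N$, with nondegenerate normal Hessian. After decreasing $\delta$, we get a tubular neighborhood $\mathcal T=\{q_2<\delta\}$ of $N$ with local coordinates $(x,v)$, where $x=q_1$ and $v^2=q_2$. The coordinate $v$ is defined up to sign, and $q:\mathcal T\setminus N\to N\times(0,\delta)$ is a double covering.

Take $\varepsilon$ small enough that Lemma 4.3 applies to $\iota$, and that $N\times(3\delta/4,\delta)$ contains a sink. Pull back the fields (1) to $M\setminus N$ by $\psi$. On $\mathcal T\setminus N$, they come from fields on $N\times(0,\delta)$. We modify the latter in two steps, both away from $t=\delta$.

First, we replace them by their images under $\Theta$. Near $t=\delta/2$, every $X_a$ now commutes with $Z=-2t\,\partial/\partial t$. So it has the form
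$$X_a=\overline X_a+f_a\cdot2t\frac{\partial}{\partial t},$$
where $\overline X_a$ is a vector field on $N$ and $f_a$ is a function on $N$.

Second, we use this formula to redefine $X_a$ for all $t\leq\delta/2$. On the corresponding part of $\mathcal T$ we obtain
$$X_a=\overline X_a+f_a\,v\frac{\partial}{\partial v},\qquad Z=-v\frac{\partial}{\partial v}.\tag{4}$$
These fields extend smoothly across $N$.

It remains to find real diagonal charts in the region where (4) holds. Fix $x_0\in N$. Take a real diagonal chart $(w_i)$ at the point $(x_0,\sqrt{\delta/2})$, with weights $\lambda_i$, and write $Zw_i=\mu_iw_i$. Since $Z$ does not vanish at this point, we may assume that $\mu_n\neq0$ and that $w_n>0$ there. Put
$$w'_n=w_n^{-1/\mu_n},\qquad w'_i=w_i\,(w'_n)^{\mu_i}\quad(i<n).$$
This is again a real diagonal chart, with weights $\lambda'_n=-\lambda_n/\mu_n$ and $\lambda'_i=\lambda_i+\mu_i\lambda'_n$.

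We have $Zw'_i=0$ for $i<n$, and $Zw'_n=-w'_n$. By (4), the functions $w'_1,\dots,w'_{n-1}$ depend only on $x$, and so they are coordinates on $N$ near $x_0$. Likewise $w'_n=v\,g(x)$ with $g>0$.

These expressions define a chart along the whole fiber over $x_0$, including $v=0$. The equations $X_aw'_i=\lambda'_i(a)\,w'_i$ are homogeneous in $v$, so they remain true wherever (4) holds.

Thus $M$ is covered by real diagonal charts. In particular the fields $X_a$ commute, and they generate an action because $M$ is closed. A point above the sink chosen in $N\times(3\delta/4,\delta)$ is fixed. ♦

## 5. Conclusions

Let $\rho$ be a totally hyperbolic action on a closed manifold $M$, and let $\phi$ be the structure given by Theorem C.

At a fixed point, the differential of $\rho(a)$ is $\operatorname{diag}(e^{\lambda_1(a)},\dots,e^{\lambda_n(a)})$, where the $\lambda_i$ form a real basis. This depends injectively and properly on $a$. So $\rho$ embeds $\mathbb R^n$ as a closed subgroup of $\operatorname{Aut}(M,\phi)$. It has finite index and finitely many orbits, by Lemma 2.2.

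Near any point of $\Omega$, the fields $X_{e_i}$ are the coordinate fields of a chart. Hence any two points of $\Omega$ are related by a local automorphism, and $\phi$ is quasihomogeneous. Together with Corollary 4.2 and Proposition 4.4, this proves Theorem A.

For Corollary 1.2, recall that closed hyperbolic manifolds have stably parallelizable finite covers [Su], and that homotopy spheres are stably parallelizable [KM]. Given $\Lambda$ and $n\geq4$, embed in $\mathbb R^{n+1}$ a finite 2-complex with fundamental group $\Lambda$. The boundary of a smooth regular neighborhood is a closed stably parallelizable $n$-manifold. Its fundamental group is $\Lambda$, because the complex has codimension at least three.

Finally, let $\Pi$ be the right-angled dodecahedron of $\mathbb H^3$, or the right-angled 120-cell of $\mathbb H^4$. In the Klein model it is a simple Euclidean polytope. Around a face of codimension $h$, the manifold $M_\Pi$ consists of $2^h$ copies of $\Pi$, arranged as orthants. The hyperbolic metrics of the copies therefore fit together, and $M_\Pi$ is homeomorphic to a closed hyperbolic manifold.

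Apply Theorem C to the action of Proposition 2.3. The sign changes preserve the generators, so they are automorphisms of $\phi$. They permute the open orbits transitively. Hence $\Omega$ is a single dense open orbit of the noncompact group $\operatorname{Aut}(M_\Pi,\phi)$. This proves Theorem B.
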